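\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\FM}{\mathfrak{M}}
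\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\HO}{H}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\length}{length}

\title{The Kodaira dimension of Hurwitz spaces of sextic covers of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every genus $g$, the Kodaira dimension of the Hurwitz space of primitive covers of degree six of a complex elliptic curve. This space has dimension $2g-2$. Its Kodaira dimension is $g-2$, increased by $2$, by $3$ and by $4$ when $g-1$ is divisible by $2$, by $3$ and by $5$ respectively. We first identify the Hurwitz space birationally with a moduli space of $E_8$-bundles on the product of the elliptic curve with a line, equivariant under the icosahedral group. Restricting these bundles to the elliptic curves gives a map to a weighted projective space of icosahedral invariants. We then prove that, up to Stein factorisation, this map is the Iitaka fibration, and that its general fibres are birational to abelian varieties.
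\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Hurwitz spaces of an elliptic curve}

Let $E$ be a complex elliptic curve. A cover $X\to E$ by a smooth connected curve is \emph{primitive} if it is surjective on fundamental groups, and \emph{simple} if all its local monodromies are transpositions. For $g\geq 2$, the primitive simple covers of degree $d$ and genus $g$ are parametrised by the Hurwitz space $H_{d,g}$. It is a finite \'etale cover of the space of configurations of $2g-2$ points of $E$, and it is irreducible by a theorem of Gabai and Kazez \cite{GK87}; see \cite[\S2.2]{CLV}.

The birational geometry of $H_{d,g}$ is understood in two directions.
\begin{enumerate}
\item In genus two, Kani \cite{Kani03} identified the space of covers modulo translations with an open subset of the modular curve $X(d)$. This curve is rational for $d\leq 5$, elliptic for $d=6$, and of general type for $d\geq 7$.
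\item In degree at most five, one has the structure theorems of Miranda, Casnati and Ekedahl \cite{Mir85,CE96,Cas96}. Kanev used them to prove that the fibres of the determinant map $H_{d,g}\to\Pic^{g-1}(E)$ are unirational for $d=3,4$, and for $d=5$ and $g>21$; see \cite{Kan13} and the references there. In these cases the Kodaira dimension is $-\infty$.
\end{enumerate}
Degree six is the first degree beyond the reach of these structure theorems; see the discussion in \cite[\S1]{LVW}. For covers of the line, Geiss \cite{Gei12} proved unirationality in degree six for a finite list of genera, and Farkas and Mullane \cite{FaM} studied the Kodaira dimension for degrees that are large compared with the genus. Over an elliptic curve, the following question has, to our knowledge, not been answered for any $g\geq 3$.

\begin{question}\label{q:main}
What is the Kodaira dimension of $H_{6,g}$, and what is its Iitaka fibration?
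\end{question}

We answer Question \ref{q:main} in every genus. From now on, we write $H_g=H_{6,g}$.

\subsection{Main results}

\subsubsection{The Kodaira dimension}
Put $\epsilon_n=1$ if $n$ divides $g-1$, and $\epsilon_n=0$ otherwise.

\begin{theorem}[$\subset$ Theorem \ref{t:final} + Appendix \ref{a:two}]\label{t:A}
For every complex elliptic curve $E$ and every $g\geq 2$,
\[
\kappa(H_g)=g-2+2\epsilon_2+3\epsilon_3+4\epsilon_5 .
\]
\end{theorem}

In particular, the Kodaira dimension is asymptotic to half of the dimension, and it is not monotone in $g$. The first values are as follows.
\[
\begin{array}{c|cccccccccc}
g&2&3&4&5&6&7&8&9&10&11\\ \hline
\dim H_g&2&4&6&8&10&12&14&16&18&20\\
\kappa(H_g)&0&3&5&5&8&10&6&9&11&15
\end{array}
\]
Translations trivialise the determinant map after pullback by an isogeny. The components of its fibres therefore have the same Kodaira dimension as $H_g$, and we obtain the sextic counterpart of Kanev's theorem.

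\begin{corollary}
The components of the fibres of $H_g\to\Pic^{g-1}(E)$ are of general type if and only if $g=3$ or $g=4$.
\end{corollary}

\subsubsection{The Iitaka fibration}
The primes $2$, $3$ and $5$ come from the icosahedron. Let $\Gamma\subset\PGL_2$ be the icosahedral group, let $\tG\subset\SL_2$ be its preimage, and let $R_m$ be the space of $\tG$-invariant binary forms of degree $m$. Let
\[
(a_0,\dots,a_8)=(1,2,2,3,3,4,4,5,6)
\]
be the marks of the affine diagram of type $E_8$. We denote by $B_g$ the weighted projective space of the graded vector space $\bigoplus_{i=0}^8R_{(2g-2)a_i}$, whose $i$th summand has weight $a_i$.

\begin{theorem}[= Theorem \ref{t:birational} + Theorem \ref{t:final}]\label{t:B}
Let $g\geq 3$.
\begin{enumerate}
\item The space $H_g$ is birational to a component of the stack of $\Gamma$-equivariant principal $E_8$-bundles on $E\times\PP^1$ with second Chern class $2g-2$.
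\item The restrictions of these bundles to the curves $E\times\{x\}$ define a dominant rational map $\sigma\colon H_g\dashrightarrow B_g$. The components of its general fibre are birational to abelian varieties.
\item The Stein factorisation of $\sigma$ is the Iitaka fibration of $H_g$.
\end{enumerate}
\end{theorem}

\subsubsection{Ingredients of the proof}
The link between sextic covers and $E_8$ is Borovik's subgroup \cite{Bor89}: the group $E_8(\C)$ contains an icosahedral subgroup with centraliser $S_6$. This gives a rigid equivariant bundle on $\PP^1$ with automorphism group $S_6$. It plays the role which the open orbit of a prehomogeneous vector space plays in degrees three to five \cite{WY92}. A sextic cover of $E$ becomes a family of bundles on $\PP^1$ parametrised by $E$. We then exchange the two factors and apply the spectral description of principal bundles on elliptic fibrations, due to Friedman, Morgan and Witten \cite{FMW97,FM00} and to Donagi \cite{Don97}. This gives the upper bound for $\kappa(H_g)$.

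The lower bound follows the plan of Harris and Mumford \cite{HM82}: one writes the canonical class as an effective divisor and controls the singularities. We express it through the Bogomolov discriminants of two bundles of rank five. One is the dual of the Tschirnhausen bundle, and the other corresponds to the exotic invariants of \cite{CVZ}. Discriminants were used in this way by Stankova \cite{Sta00}, and over elliptic curves by Bujokas and Patel \cite{BP}. Twisting by components of the degenerate fibres to improve the boundary coefficients is an idea of van der Geer and Kouvidakis \cite{vdGK17}.

\subsection{More questions}
We do not compute the number of components of the general fibre of $\sigma$. We also do not know how to read the abelian varieties of Theorem \ref{t:B} directly from the cover $X\to E$. Their dimension is $g-2\epsilon_2-3\epsilon_3-4\epsilon_5$.

\subsection{Conventions and notations}
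\begin{itemize}
\item We work over $\C$. The Kodaira dimension of a variety is that of a smooth projective model. Numerical equivalence is denoted by $\equiv$.
\item Except in Appendix \ref{a:two}, we assume $g\geq 3$. We put $k=g-1$ and $b=2k$, so that $b$ is the number of branch points.
\item The group $G$ is simple of type $E_8$, with Lie algebra $\Fg$. We identify its roots and coroots. For a $G$-bundle $P$, we put $c_2(P)=c_2(\ad P)/60$.
\item The projections of $E\times\PP^1$ to $\PP^1$ and to $E$ are $p$ and $q$. The restrictions of a bundle $P$ to $E\times\{x\}$ and to $\{e\}\times\PP^1$ are $P_x$ and $P^e$.
\item For $n=2,3,5$, we fix a point $x_n\in\PP^1$ whose stabiliser $\langle\gamma_n\rangle\subset\Gamma$ has order $n$.
\item We denote by $\rho_1$ and $\rho_2$ the five-dimensional representations of $S_6$ attached to the partitions $(5,1)$ and $(3,3)$. A transposition has the eigenvalue $-1$ with multiplicity $j$ in $\rho_j$.
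\item If $Z$ is the normal $S_6$-closure of a sextic cover of a normal variety, then $\CV_j=(\CO_Z\otimes\rho_j)^{S_6}$ is a reflexive sheaf of rank five on that variety.
\end{itemize}

\section{Principal bundles on curves of genus zero and one}

In this section, we collect the facts about $G$ and about $G$-bundles on which the paper relies.

\subsection{Icosahedral subgroups}

\begin{theorem}[Borovik, Lusztig]\label{t:borovik}
Let $\varphi\colon\Gamma\to G$ be a homomorphism whose centraliser $S$ is finite. Then $S\cong S_6$ and $\Fg^S=0$. The centraliser of $\varphi(\gamma_5)$ is a group $L\cong(\SL_5\times\SL_5)/\mu_5$.
\end{theorem}

Borovik \cite{Bor89} constructed an icosahedral subgroup with these properties; see also \cite{LS90}. Lusztig \cite{Lus03} proved that the icosahedral subgroups with finite centraliser are all conjugate.

We shall use the standard decomposition of $\Fg$ under $L$. Each of the four nontrivial eigenspaces of $\varphi(\gamma_5)$ has the form $V_1\otimes\Lambda^2V_2$, where $V_1$ is a five-dimensional representation of one factor $\SL_5$ and $V_2$ is a five-dimensional representation of the other.

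\subsection{Bundles on an elliptic curve}\label{ss:elliptic}

Let $\CW=[(\C^9\smallsetminus 0)/\Gm]$ be the weighted projective stack with weights $a_0,\dots,a_8$. Let $\varpi$ be the fundamental coweight of the trivalent node of the diagram of $G$. Its weight spaces in $\Fg$ of weights $0,1,\dots,6$ have dimensions $36,30,30,20,15,6,5$. Hence, for a root of unity $\zeta$,
\begin{equation}\label{e:varpi}
\dim\Fg^{\varpi(\zeta)}=136,\ 86,\ 48\quad\text{if $\zeta$ has order $2$, $3$, $5$ respectively.}
\end{equation}
Let $\CL$ be the positive generator of $\Pic(\Bun_G(E))$. In a family $P$, the rational class $c_1(\CL)$ is the direct image of $c_2(P)$.

\begin{theorem}[{\cite{Loo76,Las98,FM00}; see \cite{Dav19} for the formulation with stacks}]\label{t:FM}
\leavevmode
\begin{enumerate}
\item There are sections $\vartheta_i\in\HO^0(\Bun_G(E),\CL^{a_i})$, for $0\leq i\leq 8$, whose common zeros are the unstable bundles. They define a morphism $\vartheta\colon\Bun_G^{\mathrm{ss}}(E)\to\CW$.
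\item The morphism $\vartheta$ has a section $\xi\colon\CW\to\Bun_G^{\mathrm{ss}}(E)$, and $h^0(\ad\xi(y))=8$ for every point $y$ of $\CW$.
\end{enumerate}
\end{theorem}

The section $\xi$ is a family of bundles for the parabolic subgroup defined by $\varpi$, and $\Gm$ acts through the centre $\varpi(\Gm)$ of the Levi subgroup. Thus an element $\zeta\in\Gm$ of the stabiliser of $y$ acts on $\xi(y)$ by an automorphism which is pointwise conjugate to $\varpi(\zeta)$.

We call a semistable bundle $P$ \emph{regular} if the differential $\HO^1(E,\ad P)\to T_{\vartheta(P)}\CW$ is bijective. This is an open condition. It holds for the bundles $\xi(y)$, because $\xi$ is a section and both spaces have dimension eight.

By Atiyah's classification \cite{At57}, the semistable vector bundles of degree zero on $E$ form the tensor category of representations of $\mathbf D\times\mathbf G_{\mathrm a}$, where $\mathbf D$ is the diagonalisable group with character group $\Pic^0(E)$. A semistable $G$-bundle $P$ is therefore given by a homomorphism $\mathbf D\times\mathbf G_{\mathrm a}\to G$, and $\Aut(P)$ is the centraliser of this homomorphism. Moreover, $P$ is S-equivalent to a bundle induced from a maximal torus \cite{Las98}. The Jordan--H\"older factors of $\ad P$ thus form a divisor $8[\CO]+Z(P)$ on $\Pic^0(E)$, where $Z(P)$ is effective of degree $240$ and varies algebraically with $P$.

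We call $P$ \emph{toral} if $\CO\notin Z(P)$. In that case, $T=\Aut(P)^\circ$ is a maximal torus of $G$, and $P$ and its small deformations are induced from $T$-bundles. Toral bundles are open and dense in $\Bun_G(E)$.

\begin{lemma}\label{l:toral}
For $n=5,6$, let $o_n\in\CW$ be the coordinate point of weight $n$. Then $\xi(o_n)$ is toral, and $Z(\xi(o_n))$ is supported on the $n$-torsion points. In particular, $Z(\xi(o_5))$ and $Z(\xi(o_6))$ are disjoint.
\end{lemma}
\begin{proof}
Put $P=\xi(o_n)$. No other weight is divisible by $n$. Hence the stabiliser $\mu_n$ has no invariants in $T_{o_n}\CW=\HO^1(\ad P)$, nor in the dual space $\HO^0(\ad P)$. The image of $\mathbf G_{\mathrm a}$ is central in $\Aut(P)$, so it is trivial, and $\Aut(P)$ is reductive.

Over the regular locus, the spaces $\HO^0(\ad)$ form a vector bundle of Lie algebras. They are abelian, since toral bundles are dense. Therefore $T=\Aut(P)^\circ$ is a torus of dimension eight. The image of $\mathbf D$ centralises $T$, so it lies in $T$. It defines a point $\tau\in\Pic^0(E)\otimes X_*(T)$ on which no root vanishes. Finally, $\mu_n$ fixes $\tau$, and the sum of the elements of $\mu_n$ acts by zero on $X_*(T)$. Thus $n\tau=0$.
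\end{proof}

\subsection{Equivariant bundles on the line}

By Grothendieck's theorem, a $G$-bundle on $\PP^1$ is isomorphic to the bundle $P_\lambda$ induced from $\CO(1)$ by a unique dominant cocharacter $\lambda$, called its \emph{type}. The bundle $P_\lambda$ is $\SL_2$-equivariant.

\begin{lemma}\label{l:split}
Every $\Gamma$-equivariant $G$-bundle of type $\lambda$ is isomorphic to $P_\lambda$, with the action of $\tG$ twisted by a homomorphism $\psi\colon\tG\to Z_G(\lambda)$. In particular, there are countably many isomorphism classes, and $\lambda(\Gm)$ acts by equivariant automorphisms.
\end{lemma}
\begin{proof}
We have $\Aut(P_\lambda)=U\rtimes Z_G(\lambda)$, where $U$ is unipotent and $Z_G(\lambda)$ commutes with $\SL_2$. An equivariant structure gives a finite subgroup of $U\rtimes(Z_G(\lambda)\times\tG)$ mapping isomorphically onto $\tG$. It is conjugate under $U$ to a subgroup of $Z_G(\lambda)\times\tG$. For each $\lambda$, there are finitely many conjugacy classes of homomorphisms $\psi$.
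\end{proof}

Consequently, in a family of equivariant bundles over an irreducible variety, the isomorphism class is constant on a dense open subset. The Kodaira--Spencer map then vanishes at a general point.

Let $P$ be an equivariant bundle, and let $d_n$ be the dimension of the space of $\gamma_n$-invariants in the fibre of $\ad P$ at $x_n$. Since $\ad P$ is self-dual, the Riemann--Roch formula on the orbifold $[\PP^1/\Gamma]$ reads
\begin{equation}\label{e:RR}
\dim\HO^0(\ad P)^\Gamma-\dim\HO^1(\ad P)^\Gamma=\tfrac12(d_2+d_3+d_5-248).
\end{equation}

\section{Sextic covers and equivariant bundles}\label{s:dictionary}

In this section, we fix a homomorphism $\varphi$ as in Theorem \ref{t:borovik}. We denote by $P^\varphi$ the trivial $G$-bundle on $\PP^1$ with the action of $\Gamma$ given by $\varphi$. It is rigid, with automorphism group $S$. A family of equivariant bundles isomorphic to $P^\varphi$ is therefore the same thing as an $S$-torsor. We describe how such a family degenerates.

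\subsection{The local model}

A \emph{root homomorphism} $\iota\colon\SL_2\to G$ is an isomorphism onto a conjugate of the subgroup attached to a root. The centraliser of its image is a group of type $E_7$, and $Z_G(\iota(-1))=\iota(\SL_2)\cdot E_7$.

\begin{definition}
An involution $s\in S$ is \emph{admissible} if there are a root homomorphism $\iota$ and a homomorphism $\psi\colon\tG\to E_7=Z_G(\iota)$ such that $s=\iota(-1)$ and $\varphi=\iota|_{\tG}\cdot\psi$.
\end{definition}

The pair $(\iota,\psi)$ is determined by $s$. Indeed, $s$ determines the two simple factors of its centraliser. The lift of $\varphi$ to their direct product is unique because $\tG$ is perfect. Finally, an automorphism of $\SL_2$ which fixes $\tG$ pointwise is trivial.

Consider the $\SL_2$-equivariant extensions
\[
0\to\CO(-1)\to U_t\to\CO(1)\to0,\qquad t\in\C=\HO^1(\PP^1,\CO(-2)),
\]
where $U_1=\C^2\otimes\CO$ is the Euler extension. For an admissible $s$, let $Q^s_t$ be the $G$-bundle induced from $U_t$ by $\iota$, with the action of $\tG$ twisted by $\psi$. It is $\Gamma$-equivariant, and $Q_1^s=P^\varphi$. If $t=u^2\neq0$, there is a unique isomorphism $U_t\cong U_1$ acting on the subbundle and the quotient by $u^{-1}$ and $u$. The family $Q^s$ thus has monodromy $s$ around $t=0$. In the same way, replacing $t$ by a unit multiple does not change this extension of the family across $t=0$.

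\begin{lemma}\label{l:local}
Let $P$ be a family of equivariant bundles over a germ of smooth curve, with general member $P^\varphi$ and special member of type $\lambda\neq0$. Let $l$ be the length of the first direct image of $\ad P\otimes\CO_{\PP^1}(-1)$.
\begin{enumerate}
\item If $\lambda$ is a root, then $P$ is the pullback of $Q^s$ by a function $t$, for some admissible $s$, and $l=60\ord(t)$.
\item If $\lambda$ is not a root, then $l\geq92$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\iota$ be the root homomorphism attached to $\lambda$. The homomorphism $\psi$ of Lemma \ref{l:split} has values in the derived group $E_7$ of $Z_G(\lambda)$. The construction above, applied to $(\iota,\psi)$, gives a deformation $Q_t$ of the special member. It is miniversal, because $\HO^1(\ad P_\lambda)=\HO^1(\CO(-2))$. Hence $P$ is a pullback of it. It follows that $Q_1\cong P^\varphi$, and after conjugation we have $\varphi=\iota|_{\tG}\cdot\psi$.

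We have $\ad Q_t=\CO^{133}\oplus U_t^{56}\oplus\Sym^2U_t$. The cohomology of $U_t(-1)$ is computed by multiplication by $t$. That of $(\Sym^2U_t)(-1)$ is computed by $t^2$ times an isomorphism $\HO^0(\CO(1))\to\HO^1(\CO(-3))$. Thus $l=(56+4)\ord(t)$.

(2) We have $l\geq h^1(\ad P_\lambda(-1))=\sum_{\alpha>0}\langle\alpha,\lambda\rangle$, which is twice the height of $\lambda$. The highest root is a fundamental weight of height $29$, and the other fundamental weights have height at least $46$.
\end{proof}

\subsection{The fibre at a vertex of the icosahedron}

In a family with general member $P^\varphi$, the element $\gamma_5$ acts on the restriction to $x_5$ by an automorphism pointwise conjugate to $\varphi(\gamma_5)$. This reduces the structure group of the restriction to $L$. We obtain two $\PGL_5$-bundles on the base of the family.

\begin{proposition}\label{p:dictionary}
Assume that an admissible involution exists. Then there is an isomorphism $S\cong S_6$ with the following properties.
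\begin{enumerate}
\item The admissible involutions are the transpositions.
\item Let $M$ be a smooth variety, let $J\subset M$ be a smooth divisor, and consider an $S_6$-torsor on $M\smallsetminus J$ whose local monodromies are transpositions. The corresponding family of copies of $P^\varphi$ has a unique extension $P$ to $M\times\PP^1$ which, locally along $J$, is the pullback of some $Q^s$ by a reduced equation of $J$.
\item The two $\PGL_5$-bundles defined by $P|_{M\times\{x_5\}}$ are those of $\CV_1$ and $\CV_2$, or those of their duals.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $s=\iota(-1)$ be admissible. Fix a parametrisation of the maximal torus of $\SL_2$ which contains the lifts of $\gamma_5$, and let $\theta$ be the restriction of $\iota$ to this torus. Then $\theta$ is a cocharacter of $L$ and a root of $G$. The element $\varphi(\gamma_5)$ acts on its root space by a primitive fifth root of unity which does not depend on $s$.

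Write the corresponding eigenspace of $\Fg$ as $V_1\otimes\Lambda^2V_2$. Since $\theta$ is a weight of this representation, its images in $\PGL(V_1)$ and $\PGL(V_2)$ are
\begin{equation}\label{e:theta}
u\mapsto\mathrm{diag}(u,1,1,1,1),\qquad u\mapsto\mathrm{diag}(u,u,1,1,1).
\end{equation}
The inclusion $S\subset L$ lifts to $\SL_5\times\SL_5$, because $\HO^2(S_6,\mu_5)=0$. The representations $V_1$ and $V_2$ of $S$ are irreducible, because $\Fg^S=0$. Up to the sign character, the five-dimensional irreducible representations of $S_6$ are $\rho_1$ and $\rho_2$, and the outer automorphism exchanges them. We choose $S\cong S_6$ so that $V_1$ is $\rho_1$ up to sign.

By \eqref{e:theta}, the involution $s=\theta(-1)$ has eigenvalues of multiplicities $1$ and $4$ on $V_1$. It is therefore a transposition. Its multiplicities on $V_2$ are $2$ and $3$, so $V_2$ is $\rho_2$ up to sign. Admissibility is invariant under conjugation in $S$, and (1) follows.

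\'Etale locally along $J=\{t=0\}$, the torsor is induced from the double cover $u^2=t$, with monodromy a transposition $s$. The model $Q^s$ extends the family there. This extension depends neither on $t$ nor on the trivialisation of the torsor, because $(\iota,\psi)$ is determined by $s$. The local extensions therefore glue, which proves (2).

At $x_5$, the bundle $U_t$ is the sum of the two eigenlines of a lift of $\gamma_5$. A frame of $Q^s$ at $x_5$ thus differs from a flat frame by $\theta(u)^{\pm1}$, with a sign independent of $s$. A frame of $\CV_j$ is obtained from a flat frame by multiplying the $(-1)$-eigenspace of $s$ by $u$. As $\rho_j$ is self-dual, (3) follows from \eqref{e:theta}.
\end{proof}

\section{The spectral map}

In this section, we construct a moduli space of equivariant bundles from spectral data. We then show that it is birational to $H_g$.

\subsection{The moduli stack}

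Let $\FM$ be the stack of $\Gamma$-equivariant $G$-bundles $P$ on $E\times\PP^1$ such that $c_2(P)=b$ and every $P_x$ is semistable and regular. Such a bundle defines an equivariant map $f\colon\PP^1\to\CW$ with $f^*\CO(1)\cong\CO(b)$. The $\Gamma$-linearisation of $\CO(b)$ is unique. The map $f$ is therefore given by forms $f_i\in R_{a_ib}$ without common zero, well defined up to the action of $\Gm$. This defines the \emph{spectral map}
\[
\sigma\colon\FM\to B_g .
\]

\begin{proposition}\label{p:smooth}
The stack $\FM$ is a smooth Deligne--Mumford stack of dimension $b$. The map $\sigma$ lifts to a smooth morphism to the weighted projective stack underlying $B_g$, with relative tangent space $\HO^1(\PP^1,p_*\ad P)^\Gamma$. Moreover,
\[
\dim B_g=g-2+2\epsilon_2+3\epsilon_3+4\epsilon_5 .
\]
\end{proposition}
\begin{proof}
Regularity gives $R^1p_*\ad P\cong f^*T_\CW$, and $p_*\ad P$ is the dual bundle. The Euler sequence
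\[
0\to\CO\to\textstyle\bigoplus_i\CO(a_ib)\to f^*T_\CW\to0
\]
then shows that $\HO^0(\ad P)=\HO^2(\ad P)=0$. Hence $\FM$ is smooth and Deligne--Mumford. The Leray spectral sequence gives
\[
0\to\HO^1(p_*\ad P)^\Gamma\to\HO^1(\ad P)^\Gamma\to\Big(\textstyle\bigoplus_iR_{a_ib}\Big)\Big/\C\to0,
\]
and the surjection is the differential of $\sigma$.

We have $\chi(\ad P)=-60b$. An element $\gamma\neq1$ of $\Gamma$ fixes two copies of $E$. Their normal bundles are trivial, and the eigenbundles of $\gamma$ on them have degree zero by semistability. By the holomorphic Lefschetz formula, $\gamma$ has trace zero on $\HO^1(\ad P)$. Thus $\dim\HO^1(\ad P)^\Gamma=60b/60=b$.

Finally, with braces denoting fractional parts,
\[
\dim R_{2m}=1+\frac m{30}-\Big\{\frac m2\Big\}-\Big\{\frac m3\Big\}-\Big\{\frac m5\Big\}.
\]
We have $\sum_ia_i=30$. If $n$ does not divide $k$, the sum $\sum_i\{a_ik/n\}$ equals $2$, $3$, $4$ for $n=2$, $3$, $5$ respectively. Therefore
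\[
\dim B_g=8+k-2(1-\epsilon_2)-3(1-\epsilon_3)-4(1-\epsilon_5).\qedhere
\]
\end{proof}

\subsection{A first bundle}

The numbers $d_n$ of \eqref{e:RR} for the bundle $P^e$ do not depend on $e$, and they are locally constant on $\FM$.

\begin{proposition}\label{p:first}
There is a bundle $P$ in $\FM$ with the following properties.
\begin{enumerate}
\item We have $(d_2,d_3,d_5)=(120,80,48)$.
\item There are points $x',x''\in\PP^1$ such that $Z(P_{x'})$ and $Z(P_{x''})$ are disjoint.
\item For general $x$, the bundle $P_x$ is toral and $f(x)$ has trivial stabiliser.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $F_{12},F_{20},F_{30}$ be the invariant forms which vanish on the orbits of $x_5,x_3,x_2$. Since $k\geq2$, we may write $k=2i+3j$ with $i,j\geq0$. For a general constant $c$, consider
\[
f=(0,\dots,0,\;cF_{20}^iF_{30}^j,\;F_{12}^k)\colon\PP^1\to\CW .
\]
Its image is the line joining $o_5$ and $o_6$. By Lemma \ref{l:toral}, the bundle $P=f^*\xi$ belongs to $\FM$ and satisfies (2) and (3). Each $f(x_n)$ is $o_5$, $o_6$ or a general point of that line, so each $P_{x_n}$ is toral.

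We modify $P$ along the three special orbits to obtain (1). Let $\Delta$ be a small disc around $x_n$, with a coordinate $z$ which $\gamma_n$ multiplies by a root of unity $\zeta$. The torus $T=\Aut(P_{x_n})^\circ$ acts on $P|_{E\times\Delta}$ and is normalised by $\gamma_n$. Given a cocharacter $\mu$ of $T$ fixed by $\gamma_n$, we remove $P|_{E\times\Delta}$ and glue it back by means of $\mu(z)$. We do the same, by transport of structure, at the other points of the orbit.

The action of $\Gamma$ extends to the new bundle, and the action of $\gamma_n$ at $x_n$ is multiplied by $\mu(\zeta)^{\pm1}$. The isomorphism classes of the bundles $P_x$ do not change. Hence the degree of $f$ does not change either, and the new bundle lies in $\FM$ and satisfies (2) and (3). It remains to choose $\mu$.

Suppose first that $n$ divides $k$. Then $\gamma_n$ acts trivially on the fibre of $\CO(b)$ at $x_n$, and hence on $P_{x_n}$. For $n=2,3,5$, we choose $\mu$ so that the centraliser of $\mu(\zeta)$ has type $D_8$, $A_8$, $A_4\times A_4$ respectively. These groups have the required dimensions.

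Suppose now that $n$ does not divide $k$. Then $\gamma_n$ acts through an element of order $n$ of the stabiliser of $f(x_n)$, and $d_n$ is given by \eqref{e:varpi}. For $n=5$, we take $\mu=0$. For $n=2,3$, we have $f(x_n)=o_6$. The space of $\gamma_n$-invariants in $\operatorname{Lie}T=T_{o_6}^*\CW$ has dimension $r=4$ for $n=2$, and $r=2$ for $n=3$. Let $\Phi$ be the set of roots fixed by $\gamma_n$. It is a simply laced root system of rank at most $r$. Let $\Phi_0\subset\Phi$ consist of the roots on whose root spaces $\gamma_n$ acts trivially. Then
\[
d_n=r+\frac{240-|\Phi|}{n}+|\Phi_0| .
\]
We have $|\Phi|\leq24$ for $n=2$, and $|\Phi|\leq6$ for $n=3$. The values $d_2=136$ and $d_3=86$ therefore force $\Phi_0=\Phi$, of type $D_4$ and $A_2$ respectively. We take for $\mu$ a root in $\Phi$. After the modification, $\Phi_0$ consists of the $\alpha\in\Phi$ such that $n$ divides $\langle\alpha,\mu\rangle$. It has $8$ elements for $n=2$, and none for $n=3$. This gives $d_2=120$ and $d_3=80$.
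\end{proof}

We fix such a bundle and denote by $\FM_0$ the connected component of $\FM$ which contains it. The three properties are open, so they hold at a general point of $\FM_0$.

\subsection{Comparison with the Hurwitz space}

\begin{theorem}\label{t:birational}
There is a homomorphism $\varphi$ satisfying the hypotheses of Proposition \ref{p:dictionary} such that the construction of that proposition gives a birational map $H_g\dashrightarrow\FM_0$.
\end{theorem}
\begin{proof}
Let $M$ be a connected \'etale chart of $\FM_0$. Let $m\in M$ be a general point, and let $P$ be the corresponding bundle. Put $\CT=(R^1q_*\ad P)^\Gamma$. The fibre of $\CT$ at $e$ is $\HO^1(\ad P^e)^\Gamma$. By the Leray spectral sequence, the Kodaira--Spencer map $T_mM\to\HO^0(E,\CT)$ is surjective. By \eqref{e:RR} and Proposition \ref{p:first}(1),
\begin{equation}\label{e:index}
\dim\HO^0(\ad P^e)^\Gamma=\dim\HO^1(\ad P^e)^\Gamma\qquad\text{for all }e\in E.
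\end{equation}

\emph{Step 1. The sheaf $\CT$ is torsion.} Let $N$ be its quotient by its torsion subsheaf. The Kodaira--Spencer map of the family of bundles on $\PP^1$ parametrised by $E\times M$ vanishes at a general point. The surjection $T_mM\to\HO^0(N)$ is therefore zero, and $\HO^0(N)=0$.

Let $\Sigma\subset\PP^1$ be any union of sufficiently many free orbits. Then $R^1q_*(\ad P(\Sigma))=0$, so the connecting homomorphism gives a surjection
\[
\bigoplus_{x\in\Sigma/\Gamma}\ad P_x\to\CT\to N .
\]
The source is semistable of degree zero, so all the Harder--Narasimhan slopes of $N$ are nonnegative. Assume that $N\neq0$. Since $\HO^0(N)=0$, the bundle $N$ is semistable of degree zero, and it has a quotient $\ell\in\Pic^0(E)$ with $\ell\neq\CO$. Varying $\Sigma$, we find that $\Hom(\ad P_x,\ell)\neq0$ for infinitely many $x$, and hence for all $x$. This contradicts Proposition \ref{p:first}(2).

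By \eqref{e:index} and Lemma \ref{l:split}, the bundle $P^e$ for general $e$ is now of the form $P^\varphi$, where $\varphi$ has finite centraliser. The support of $\CT$ is the set of \emph{jumping points}, that is, the points $e$ where $P^e$ has nonzero type. Moreover $(q_*\ad P)^\Gamma=0$, so $T_mM=\HO^0(\CT)$, and $\CT$ has length $b$.

\emph{Step 2. There are $b$ jumping points.} Let $e$ be a jumping point, and let $J\subset E\times M$ be the reduced jumping locus. Since $m$ is general, $J$ is \'etale over $M$ at $(e,m)$, and the Kodaira--Spencer map
\[
T_{(e,m)}(E\times M)\to\HO^1(\ad P^e)^\Gamma
\]
vanishes on the tangent space of $J$. It is surjective, because $\CT$ is torsion. Both spaces in \eqref{e:index} therefore have dimension one, and the identity component of the group of equivariant automorphisms of $P^e$ is $\Gm$.

Let $t$ be a coordinate on the formal miniversal deformation of $P^e$ in which $\Gm$ acts linearly, say with weight $r$. On this deformation, the invariant part of the first direct image of the adjoint bundle is the cokernel of the infinitesimal action, that is, $\CO/(rt)$. We have $r\neq0$ by Step 1. The pullback of $t$ to $E\times M$ is a reduced equation of $J$, so its restriction to $E\times\{m\}$ is a uniformiser at $e$. Thus $\CT$ has length one at $e$.

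\emph{Step 3. The associated cover.} The sheaf $R^1q_*(\ad P\otimes\CO_{\PP^1}(-1))$ is torsion. Its length is $60b$, by the Riemann--Roch formula. By Lemma \ref{l:local}, each of the $b$ jumping points contributes at least $60$. Each therefore contributes exactly $60$, and near it $P$ is the pullback of some $Q^s$ by a uniformiser. In particular, admissible involutions exist.

By Proposition \ref{p:dictionary}, $P$ is the bundle attached to a simple sextic cover $X\to E$ with $b$ branch points, and $P$ and $X$ determine each other. The bundle of traceless endomorphisms of $\CV_1$ is a direct summand of $\ad P_{x_5}$. Hence $\CV_1$ is semistable, and its degree is $-k<0$. If $X$ were disconnected or not primitive, the cover would factor through an \'etale cover of $E$ of degree greater than one. This would give a nonzero subbundle of $\CV_1$ of degree zero, as in \cite[Proposition 1.2]{CLV}. So $X\to E$ belongs to $H_g$.

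The monodromy group of $X$ is $S_6$, whose centre is trivial, so $P$ has no nontrivial automorphism. We have obtained a rational map $\FM_0\dashrightarrow H_g$ which is generically injective. Both sides are irreducible of dimension $b$, so it is birational.
\end{proof}

\subsection{The fibres of the spectral map}

\begin{proposition}\label{p:fibres}
Every component of the general fibre of $\sigma\colon\FM_0\to B_g$ is birational to a connected commutative algebraic group.
\end{proposition}
\begin{proof}
Let $P$ be general. For general $x$, the identity component of $\Aut(P_x)$ is a maximal torus $T$. The group $\Aut(P_x)$ acts on $\operatorname{Lie}T=T^*_{f(x)}\CW$ through the stabiliser of $f(x)$, which is trivial. Thus $\Aut(P_x)=T$. It follows that the \'etale sheaf $\underline{\Aut}(P)$ on $\PP^1$ is commutative.

The groups $\Aut(P_x)$ all have dimension eight. Their identity components therefore form a smooth commutative affine group scheme $\CJ$ over $\PP^1$, with Lie algebra $p_*\ad P$. The $\CJ$-torsors form a smooth algebraic stack \cite[Proposition 1]{Hei10}, and so do the $\Gamma$-equivariant ones. The latter is a commutative group stack, with finite automorphism groups since $\HO^0(p_*\ad P)=0$. The coarse space $\mathbf A$ of its identity component is a connected commutative algebraic group, with Lie algebra $\HO^1(p_*\ad P)^\Gamma$.

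Twisting $P$ by a torsor does not change the isomorphism classes of the bundles $P_x$. This gives a map from $\mathbf A$ to the fibre of $\sigma$ through $P$. It is \'etale at the origin, by Proposition \ref{p:smooth}. Two twists are isomorphic exactly when the torsors have the same image in the abelian group $\HO^1_\Gamma(\PP^1,\underline{\Aut}(P))$. The component of the fibre through $P$ is therefore birational to a quotient of $\mathbf A$ by a finite subgroup.
\end{proof}

\section{The canonical class}

In this section, we prove that the canonical class dominates a positive multiple of the class defining $\sigma$. Theorems \ref{t:A} and \ref{t:B} follow.

\subsection{Boundary divisors and clusters}

Let $\overline H$ be the normalisation of $\Sym^bE$ in the function field of $H_g$. We choose a smooth projective variety $Y$ with a birational morphism $\nu\colon Y\to\overline H$ such that $\sigma\colon Y\to B_g$ is a morphism. We put $\Lambda=\sigma^*\CO(1)$; this is a semiample $\Q$-divisor class. We fix a dense open subset of $Y$ which is open in both $H_g$ and $\FM_0$, and whose complement is a divisor. The components $D$ of this complement are the \emph{boundary divisors}.

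Let $t_1,\dots,t_b$ be the branch points, in a flat coordinate on $E$. The form $\eta=dt_1\wedge\dots\wedge dt_b$ is defined up to sign, and it has neither zeros nor poles on $H_g$. With $\ell_D=1+\ord_D(\eta)$, we get
\begin{equation}\label{e:K}
K_Y\sim_\Q\sum_D(\ell_D-1)D .
\end{equation}

Near a general point of $D=\{y=0\}$, the $t_i$ are Puiseux series in $y$. Following the terminology of \cite{DDMM}, a \emph{cluster} is a set $I$ of $m_I\geq2$ indices of the form $\{j:\ord(t_j-t_i)\geq d\}$, with $d>0$. Its \emph{depth} $d_I$ is the minimum of $\ord(t_i-t_j)$ for $i,j\in I$. We put $\delta_I=d_I$ if $I$ is maximal. Otherwise, we put $\delta_I=d_I-d_{I'}$, where $I'$ is the smallest cluster strictly containing $I$.

Let $c_I\in S_6$ be the monodromy along a circle enclosing exactly the points of $I$. It is a product of $m_I$ transpositions. We call $I$ \emph{reduced} if $c_I$ is not a product of fewer transpositions.

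For $j=1,2$, we write the eigenvalues of $\rho_j(c_I)$ as $e^{2\pi i\alpha_{j1}},\dots,e^{2\pi i\alpha_{j5}}$, with
\begin{equation}\label{e:exponents}
\sum_l\alpha_{jl}=\frac{jm_I}2,\qquad\max_l\alpha_{jl}-\min_l\alpha_{jl}\leq1 .
\end{equation}
This is possible because $\det\rho_j(c_I)=(-1)^{jm_I}$. We define
\[
v_I=\sum_{j,l}\Big(\alpha_{jl}-\frac{jm_I}{10}\Big)^2,\qquad w_I=\frac{m_I}2-1+v_I,\qquad A_D=\ell_D+\sum_I\delta_I\Big(v_I-\frac{m_I}2\Big).
\]
Clearly $w_I\geq m_I/2-1\geq0$.

\subsection{A formula for the canonical class}\label{ss:formula}

We choose a finite normal Galois cover $Y'\to Y$ on which the branch points are ordered, with sufficiently divisible ramification along each boundary divisor. In this subsection and in Lemma \ref{l:bubble}, we remove closed subsets of codimension at least two from $Y$ whenever convenient. This does not affect divisor classes. We regard a class on $Y'$ as a class on $Y$ by taking its direct image and dividing by the degree.

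We may thus assume that $Y'$ is smooth. Let $\pi\colon\CE\to E\times Y'$ be the stable model of the family of curves $(E,t_1,\dots,t_b)$. The branch points give disjoint sections $\Sigma_i$ of its smooth locus. Over a boundary divisor, each cluster $I$ gives an exceptional component. It is attached to the component above it along a node $zz'=y^{\delta_I}$, where depths are now measured on $Y'$. By the choice of $Y'$, these integers $\delta_I$ are divisible by $60$, and the normalised sextic cover of $\CE$ is unramified in codimension one outside the $\Sigma_i$.

Proposition \ref{p:dictionary} gives a family $P$ of equivariant bundles on $\PP^1$, parametrised by the complement in $E\times Y'$ of the locus where branch points collide. That locus has codimension two. Bundles for a reductive group extend over the points of codimension two of a smooth variety. Hence $P_{x_5}$ extends to an $L$-bundle on $E\times Y'$. Let $\Theta$ be the class of $\CL$ for this family. Since its general member is semistable, some $\vartheta_i$ is nonzero on it, and
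\begin{equation}\label{e:effective}
\Theta\text{ is $\Q$-linearly equivalent to an effective divisor.}
\end{equation}
For a sheaf of rank five, put $\Delta=\frac1{10}c_1^2-\ch_2$. This class is invariant under duality and under tensoring with line bundles. Both factors $\SL_5$ of $L$ have Dynkin index one in $G$. By Proposition \ref{p:dictionary}(3), $\Theta$ is therefore the direct image of $\Delta(\CV_1)+\Delta(\CV_2)$ under $E\times Y'\to Y'$.

\begin{proposition}\label{p:K}
There is an effective $\Q$-divisor $R$ on $Y$ such that
\[
K_Y\equiv2\Theta+R+\sum_D(A_D-1)D .
\]
\end{proposition}
\begin{proof}
We describe a $\pi$-exceptional $\Q$-divisor by its \emph{slopes}. The slope at a cluster $I$ is the coefficient of its component, minus the coefficient of the component above it, divided by $\delta_I$.

Fix $j\in\{1,2\}$. Let $T_j$ be the exceptional Weil divisor with slopes $\tau_I=-\min_l\alpha_{jl}$. It has integral coefficients because $60$ divides $\delta_I$. Let $\CF_j$ be the reflexive twist by $T_j$ of the sheaf attached to $\rho_j$ on $\CE$. The sheaves $\CV_j/\pi_*\CF_j$ and $R^1\pi_*\CF_j$ are supported in codimension at least two on $E\times Y'$. The sum of their cycles of codimension two has an effective direct image $R_j$ on $Y'$.

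We now restrict everything to the preimage $C\subset Y'$ of a general complete intersection curve of $Y$. Then $\CE$ becomes a surface with singularities of types $A_{\delta_I-1}$, and the sums below run over all clusters at all boundary points of $C$. The following facts are immediate from the local equations.
\begin{itemize}
\item Exceptional divisors with slopes $(s_I)$ and $(s'_I)$ have intersection number $-\sum_I\delta_Is_Is'_I$.
\item The divisor $K_\CE-\pi^*K_{E\times C}$ has all its slopes equal to $1$.
\item The divisor $\pi^*\pi_*\Sigma_i-\Sigma_i$ has slope $1$ at the clusters containing $i$, and slope $0$ at the others.
\end{itemize}
A section of $E\times C\to C$ has self-intersection zero. Hence $\sum_i\Sigma_i^2=-\sum_I\delta_Im_I$.

Before twisting, the sheaf attached to $\rho_j$ is an orbifold bundle with a flat logarithmic connection. Its residue along $\Sigma_i$ has the eigenvalue $\frac12$ with multiplicity $j$, and the other eigenvalues are zero. Its orbifold Chern classes are thus $c_1=-\frac j2\sum_i\Sigma_i$ and $\ch_2=\frac j8\sum_i\Sigma_i^2$. It follows that
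\[
\Delta(\CF_j)=\Big(\frac j8-\frac{j^2}{40}\Big)\sum_I\delta_Im_I,\qquad\Delta(\CF_1)+\Delta(\CF_2)=\frac14\sum_I\delta_Im_I .
\]
It also follows that $\frac15\big(c_1(\CF_j)-\pi^*c_1(\CV_j)\big)$ has slopes $s_I=\tau_I+jm_I/10$.

At the node of $I$, the local monodromy is $c_I$. The sheaf $\CF_j$ is there a sum of five reflexive modules of rank one, with classes $\beta_l=\tau_I+\alpha_{jl}$ in the local class group $\frac1{\delta_I}\Z/\Z$. No sign ambiguity arises, because $\rho_j$ is self-dual. By \eqref{e:exponents}, the $\beta_l$ lie in $[0,1]$ and have mean $s_I$. In the Riemann--Roch formula for surfaces with cyclic quotient singularities \cite{Rei87,Bla96}, such a point contributes the correction term $-\frac{\delta_I}2\sum_l\beta_l(1-\beta_l)$. Therefore
\begin{align*}
\chi(\CF_j)-\chi(\CV_j)&=\Delta(\CV_j)-\Delta(\CF_j)+\sum_I\frac{\delta_I}2\Big(5s_I(1-s_I)-\sum_l\beta_l(1-\beta_l)\Big)\\
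&=\Delta(\CV_j)-\Delta(\CF_j)+\sum_I\frac{\delta_I}2\sum_l(\beta_l-s_I)^2 .
\end{align*}
The left-hand side equals $-R_j\cdot C$. Summing over $j$, we obtain
\[
2(\Theta+R_1+R_2)\cdot C=\sum_I\delta_I\Big(\frac{m_I}2-v_I\Big).
\]
Classes of complete intersection curves span $N_1(Y)_\Q$. Hence $2(\Theta+R_1+R_2)\equiv\sum_D(\ell_D-A_D)D$ on $Y$, and we conclude by \eqref{e:K}.
\end{proof}

\subsection{The boundary coefficients}

\begin{lemma}\label{l:age}
Let $I_0$ be a maximal cluster of $D$, and let $r$ be the denominator of its depth. Then
\[
A_D\geq\sum_I\delta_Iw_I+\frac{(r-1)(r-2)}{2r}.
\]
\end{lemma}
\begin{proof}
If $z_1,\dots,z_b$ is a basis of the space of constant linear combinations of the $t_i$, then $\eta$ is a constant multiple of $dz_1\wedge\dots\wedge dz_b$. Each $dz_l$ is the product of $y^{\ord z_l}$ with a logarithmic form. Hence $\ell_D\geq\sum_l\ord z_l$.

For a cluster $I$, let $L_I$ be the span of the differences $t_i-t_j$ with $i,j\in I$. It has dimension $m_I-1$, and its elements have order at least $d_I$. Let $L'_I$ be the sum of the spaces $L_{I'}$ over the clusters $I'\subsetneq I$. We choose a basis which contains lifts of bases of all the quotients $L_I/L'_I$. This gives
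\[
\ell_D\geq\sum_Id_I\dim(L_I/L_I')=\sum_I\delta_I(m_I-1).
\]

We improve the choice for $I_0$. For $i\in I_0$, write $t_i=\bar t+c_iy^{d_{I_0}}+\cdots$, where $\bar t$ is the mean. The monodromy around $D$ permutes the distinct values of the $c_i$, and multiplies them by a primitive $r$th root of unity. Some $c_i$ is nonzero, so there is an orbit of length $r$. Every nontrivial $r$th root of unity is therefore an eigenvalue of the monodromy on $L_{I_0}/L'_{I_0}$.

We lift the corresponding $r-1$ eigenvectors to eigenvectors in $L_{I_0}$. Their orders are distinct elements of $\frac1r\Z$, and are at least $d_{I_0}$. The bound for $\ell_D$ thus increases by at least $(0+1+\dots+(r-2))/r$. The lemma follows from the definition of $A_D$.
\end{proof}

The stack of all primitive sextic covers of $E$ by smooth curves of genus $g$, simple or not, is a smooth separated Deligne--Mumford stack in which $H_g$ is dense. It is quasi-finite over $\Sym^bE$. By Zariski's main theorem, its coarse space is an open subset $H^\sm$ of $\overline H$.

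\begin{lemma}\label{l:RT}
Every nontrivial automorphism in this stack acts on the tangent space with age at least one. In particular, there are no quasi-reflections, and $H^\sm$ is $\Q$-factorial with canonical singularities.
\end{lemma}
\begin{proof}
The tangent space at $X\to E$ is the space of functions on the ramification divisor of $X$. Let $\gamma\neq1$ be an automorphism of $X$ over $E$. Its order $n$ is $2$, $3$ or $6$.

Suppose that $n<6$. The cover $X/\langle\gamma\rangle\to E$ is ramified, because $X$ is primitive. Its ramification divisor has even degree, hence degree at least two. The pullback of this divisor is contained in the ramification divisor of $X$. The tangent space therefore contains two copies of the regular representation of $\langle\gamma\rangle$, and the age is at least $n-1$.

Suppose that $n=6$. Then $X\to E$ is a ramified cyclic cover, so it has at least two branch points. At a branch point of index $2$ or $3$, the tangent space contains the permutation representation on the reduced fibre, of age $1$ or $\frac12$. At a branch point of index $6$, it contains five distinct characters, of total age at least $\frac{10}6$. In all cases the age is at least one.

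The last assertion is the Reid--Tai criterion \cite{Rei87}.
\end{proof}

\begin{proposition}\label{p:coefficients}
Let $D$ be a boundary divisor.
\begin{enumerate}
\item We have $A_D\geq1$, except possibly if $D$ is $\nu$-exceptional and $\nu(D)$ meets $H^\sm$.
\item If $D$ has a cluster with at least seven points, then $A_D>1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that some maximal cluster $I_0$ is not reduced. Then $w_{I_0}\geq2$. This is clear if $m_{I_0}\geq6$, and the finitely many other cases are listed in Appendix \ref{a:table}. Since $\delta_{I_0}\geq1/r$, Lemma \ref{l:age} gives
\[
A_D\geq\frac2r+\frac{(r-1)(r-2)}{2r}=1+\frac{(r-2)(r-3)}{2r}\geq1 .
\]
If $m_{I_0}\geq7$, then $I_0$ is not reduced and $w_{I_0}>2$. This proves (2).

Suppose now that all maximal clusters are reduced. Take a germ of curve in $Y'$ transverse to a divisor above $D$ at a general point. The normalised cover of its product with $E$ is finite and flat, and its special fibre $X_0$ is reduced and connected. At the point of a maximal cluster $I$, the discriminant of $X_0\to E$ has order $m_I$. The discriminant of the normalisation of $X_0$ has the same order, because $I$ is reduced. Thus $X_0$ is smooth, and $\nu(D)$ meets $H^\sm$.

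It remains to treat such a divisor $D$ when it is not $\nu$-exceptional. Its image in $\Sym^bE$ is then a divisor. If there is no cluster, $\eta$ is regular along $D$ and $A_D\geq1$. Otherwise there is a single cluster $I$. It has two points, and $c_I$ has cycle type $(2,2)$ or $(3)$.

The map from the stack of covers to $\Sym^bE$ has ramification index $2$ or $3$ respectively along $D$. By Lemma \ref{l:RT}, the same holds for $Y\to\Sym^bE$. The diagonal has the equation $(t_1-t_2)^2=0$, so $\delta_I=1$ or $\delta_I=\frac32$. By Appendix \ref{a:table}, we have $w_I=1$ or $w_I=\frac23$ respectively. In both cases $A_D\geq\delta_Iw_I=1$.
\end{proof}

\subsection{Extension of the spectral data}

The class $\Theta$ only involves the point $x_5$. To compare it with $\Lambda$, we have to extend $P$ along the whole line. We call a boundary divisor \emph{deep} if it has a cluster with at least twelve points.

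\begin{lemma}\label{l:bubble}
We have $\Theta\sim_\Q\Lambda+Z^+-Z^-$, where $Z^+$ and $Z^-$ are effective and $Z^-$ is supported on the deep divisors.
\end{lemma}
\begin{proof}
Let $\CF$ be the reflexive extension of $\ad P$ to $E\times Y'\times\PP^1$. Wherever $\CF$ is locally free, the bundle $P$ extends, because $\GL(\Fg)/G$ is affine. We claim that $\CF$ is locally free above the general point of every boundary divisor which is not deep.

The singular locus of $\CF$ has codimension at least three. We restrict to a general germ of curve $(C,0)$ in $Y'$ transverse to the divisor. Then $\CF$ is a reflexive sheaf on $E\times C\times\PP^1$ with finitely many singular points. Its restriction $\CF_0$ to the special fibre is torsion free. The double dual of $\CF_0$ is $\ad P'$, for an equivariant $G$-bundle $P'$ on $E\times\PP^1$. The quotient $\CQ=\ad P'/\CF_0$ is supported exactly at the singular points of $\CF$.

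We first show that the length of $\CQ$ at any point is divisible by $60$. Choose a small ball $U\subset E\times\PP^1$ around the point, and a trivialisation of $P'$ on it. This gives a topological trivialisation of $P$ on $\partial U\times C$. The class of $\CF|_{U\times\{y\}}$ relative to this trivialisation, in $K^0(U,\partial U)=\Z$, is independent of $y\in C$. For $y=0$, it is the length of $\CQ$ up to sign. For $y\neq0$, it lies in the image of $\pi_3(G)\to\pi_3(\GL(\Fg))=\Z$. This image is $60\Z$, since the adjoint representation has Dynkin index $60$.

Now let $e\in E$ be a point where $m$ branch points collide. The derived direct image of $\CF\otimes\CO_{\PP^1}(-1)$ on $E\times C$ is generically acyclic. By Lemma \ref{l:local}, its determinant divisor is $60$ times the branch divisor. Restricting to $E\times\{0\}$, we find
\[
60m=\length_eR^1q_*\big(\ad P'\otimes\CO_{\PP^1}(-1)\big)+\length_eq_*\CQ .
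\]
Every $\Gamma$-orbit in $\PP^1$ has at least twelve points. If $\CQ$ is nonzero above $e$, then $60m\geq12\cdot60$. This proves the claim.

Away from the deep divisors, we thus have a family of equivariant $G$-bundles on $E\times\PP^1$ parametrised by $Y'$. For this family, $\CL$ is the external product of $\Theta$ and $\CO_{\PP^1}(b)$. The coefficients of the binary forms $f_i=\vartheta_i(P)$ are therefore rational sections of $a_i\Theta$, with poles only along the deep divisors. These sections define $\sigma$, and the lemma follows.
\end{proof}

\subsection{The Iitaka fibration}

\begin{theorem}\label{t:final}
We have $\kappa(Y)=\dim B_g$. The components of the general fibre of $\sigma\colon Y\to B_g$ are birational to abelian varieties, and the Stein factorisation of $\sigma$ is the Iitaka fibration of $Y$.
\end{theorem}
\begin{proof}
By \eqref{e:effective}, we may choose an effective divisor $\Theta_0\sim_\Q\Theta$. For a rational number $0<\varepsilon<1$, Proposition \ref{p:K} and Lemma \ref{l:bubble} give $K_Y\equiv\varepsilon\Lambda+F$, where
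\[
F=(2-\varepsilon)\Theta_0+\varepsilon Z^+-\varepsilon Z^-+R+\sum_D(A_D-1)D .
\]
We take $\varepsilon$ small. By Proposition \ref{p:coefficients}, a negative coefficient of $F$ can then occur only on a $\nu$-exceptional divisor whose image meets $H^\sm$.

Choose an effective divisor $\Lambda_0\sim_\Q\Lambda$ which contains no $\nu$-exceptional divisor. Over $H^\sm$, the divisor $F+\varepsilon\Lambda_0-K_{Y/H^\sm}$ is numerically trivial on the fibres of $\nu$, and its direct image is effective. It is effective by the negativity lemma \cite[Lemma 3.39]{KM98}. The relative canonical divisor $K_{Y/H^\sm}$ is effective by Lemma \ref{l:RT}. Hence $F$ is effective on $Y$.

A theorem of Campana and Peternell \cite[Theorem 3.1]{CP11} states that adding a numerically trivial class to a positive multiple of $K_Y$ cannot increase its Iitaka dimension. The map $\sigma$ is dominant by Proposition \ref{p:smooth}. Therefore
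\[
\kappa(Y)\geq\kappa(Y,\varepsilon\Lambda+F)\geq\dim B_g .
\]

In particular, $Y$ is not uniruled. The commutative groups of Proposition \ref{p:fibres} are then not uniruled either, so they are abelian varieties. By easy addition, $\kappa(Y)\leq\dim B_g$. Finally, the Iitaka fibration contracts the components of the general fibre of $\sigma$, since they have Kodaira dimension zero. Its own fibres have the same dimension as these components, so it is the Stein factorisation of $\sigma$.
\end{proof}

Together with the value of $\dim B_g$ given in Proposition \ref{p:smooth}, this proves Theorem \ref{t:A} for $g\geq3$.

\appendix

\section{Covers of genus two}\label{a:two}

The construction of Proposition \ref{p:first} requires $k\geq2$. For $g=2$, we use Kani's description \cite{Kani03} instead. Every primitive cover of genus two has a unique translate which is normalised in his sense, and the normalised covers of degree $d$ form an open subset of $X(d)$. Thus $H_2$ is birational to $E\times X(6)$. The curve $X(6)$ has genus one, so $\kappa(H_2)=0$. This is the value stated in Theorem \ref{t:A}.

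\section{Clusters with at most five points}\label{a:table}

The table contains every pair $(m_I,c_I)$ with $m_I=2$, and every pair with $3\leq m_I\leq5$ which is not reduced. The exponents are those of \eqref{e:exponents}. They are read from the characters of $\rho_1$ and $\rho_2$. On the cycle types $1$, $(2)$, $(2,2)$, $(3)$, $(2,2,2)$, $(4)$, $(3,2)$, these characters take the values $5,3,1,2,-1,1,0$ and $5,1,1,-1,-3,-1,1$ respectively. The last column is computed from
\[
w_I=\frac{m_I}2-1-\frac{m_I^2}4+\sum_{j,l}\alpha_{jl}^2 .
\]
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c|c}
m_I&c_I&\text{reduced}&(\alpha_{1l})&(\alpha_{2l})&w_I\\ \hline
2&(2,2)&\text{yes}&0,0,0,\frac12,\frac12&0,0,\frac12,\frac12,1&1\\
2&(3)&\text{yes}&0,0,0,\frac13,\frac23&0,\frac13,\frac13,\frac23,\frac23&\frac23\\ \hline
2&1&\text{no}&0,0,0,0,1&0,0,0,1,1&2\\
3&(2)&\text{no}&0,0,0,\frac12,1&0,\frac12,\frac12,1,1&2\\
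4&1&\text{no}&0,0,0,1,1&0,1,1,1,1&3\\
4&(2,2)&\text{no}&0,0,\frac12,\frac12,1&\frac12,\frac12,1,1,1&2\\
4&(3)&\text{no}&0,0,\frac13,\frac23,1&\frac13,\frac23,\frac23,1,\frac43&\frac73\\
5&(2)&\text{no}&0,0,\frac12,1,1&\frac12,1,1,1,\frac32&3\\
5&(2,2,2)&\text{no}&0,\frac12,\frac12,\frac12,1&\frac12,\frac12,1,\frac32,\frac32&3\\
5&(4)&\text{no}&0,\frac14,\frac12,\frac34,1&\frac12,\frac34,1,\frac54,\frac32&\frac{11}4\\
5&(3,2)&\text{no}&0,\frac13,\frac12,\frac23,1&\frac23,\frac56,1,\frac76,\frac43&\frac73
\end{array}
\]

\end{document}
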